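\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Y}{\mathbb Y}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\msf}{\mathsf}
\newcommand{\mcal}{\mathcal}
\newcommand{\HH}{\mathcal H}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ent}{ent}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumptions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Tracy--Widom tails for non-integrable exclusion processes]{Tracy--Widom tails for non-integrable exclusion processes throughout the moderate deviations regime}
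\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tail probabilities of growth models in the Kardar--Parisi--Zhang class are expected to follow the Tracy--Widom tails on every scale below that of large deviations. Proofs of this prediction have required exact formulas for the model under study.

We prove it for a family of models with no such formulas: asymmetric exclusion processes of arbitrary finite range, with jump rates that do not increase with the jump length, started from the step. A deviation of the height function by $s$ fluctuation units has probability $\exp(-(\frac1{12}+o(1))s^3)$ in one direction and $\exp(-(\frac43+o(1))s^{3/2})$ in the other, for all $1\ll s\ll t^{2/3}$. The rates are fixed, need not be close to solvable ones, and may include bounded symmetric bond disorder.

The main step is a R\'enyi entropy inequality that compares rare events for the process with rare events for a nearest-neighbour ASEP. Combined with the monotonicity of the law on Young's lattice, it reduces the problem to a multiplicative statistic of the discrete Laguerre ensemble.
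\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In an exclusion process on $\Z$, a particle at $y$ attempts to jump to $y+k$ at rate $p(k)$, and succeeds if the target is empty. We take $p$ of finite range with positive drift, choose the unit of time so that $\sum_k kp(k)=1$, and start from the \emph{step}, in which exactly the negative sites are occupied. The height function $h_t(x)$ counts the particles in $[x,\infty)$ at time $t$. To leading order it does not depend on $p$ \cite{Rez,Rost}, and is given by
\begin{equation}\label{eq:H}
\HH(t,x)=\frac{(t-x)^2}{4t}\quad\text{for } |x|\le t,\qquad \HH(t,x)=x^-:=\max(-x,0)\quad\text{for } |x|\ge t.
\end{equation}

The nearest-neighbour cases are integrable. They are the TASEP, where $p(-1)=0$, and the ASEP, which is a degeneration of the stochastic six-vertex model. For these two, with $x/t$ fixed in $(-1,1)$, Johansson \cite{Joh} and Tracy and Widom \cite{TW09} showed that
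\begin{equation}\label{eq:TW}
\P\big(h_t(x)\ge \HH(t,x)-s\varsigma\big)\to F_{\rm GUE}(s),\qquad \varsigma=\varsigma(t,x):=2^{-4/3}\Big(1-\frac{x^2}{t^2}\Big)^{2/3}t^{1/3}.
\end{equation}
The Tracy--Widom distribution $F_{\rm GUE}$ has the tails \cite{TW94a}
\begin{equation}\label{eq:TWtails}
\log F_{\rm GUE}(-s)\sim-\frac{s^3}{12},\qquad \log\big(1-F_{\rm GUE}(s)\big)\sim-\frac43s^{3/2},\qquad s\to+\infty.
\end{equation}

Ghosal and Silva \cite{GS} asked how large $s$ may be taken, as a function of the size $N$ of the system, before a height function stops following \eqref{eq:TWtails}. For the stochastic six-vertex model they obtained both constants for $s\le N^{1/6-\delta}$, through a Riemann--Hilbert analysis of discrete orthogonal polynomial ensembles, and they left the ASEP for future work. Universality predicts much more. The tails should persist until $s$ reaches the large deviations scale, and this should have nothing to do with integrability.

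We prove both parts of this prediction for all finite-range kernels that are \emph{monotone}, meaning that
\[
p(1)\ge p(2)\ge\cdots\qquad\text{and}\qquad p(-1)\ge p(-2)\ge\cdots.
\]
Jumps chosen uniformly from $\{1,\dots,R\}$ are an example. Our main result concerns the cubic tail.

\begin{mainthm}\label{thm:A}
Let $p$ be monotone and let $x/t$ stay in a compact subset of $(-1,1)$. If $s\to\infty$ and $s/t^{2/3}\to0$, then
\[
\P\big(h_t(x)\ge \HH(t,x)+s\varsigma\big)=\exp\Big(-(1+o(1))\frac{s^3}{12}\Big).
\]
\end{mainthm}

The opposite tail is easier, and comes out of the same analysis.

\begin{mainthm}\label{thm:B}
Under the same hypotheses,
\[
\P\big(h_t(x)\le \HH(t,x)-s\varsigma\big)=\exp\Big(-(1+o(1))\frac43s^{3/2}\Big).
\]
\end{mainthm}

As is customary, we name the tails after those of $F_{\rm GUE}$, so that Theorem~\ref{thm:A} is the \emph{lower} tail and Theorem~\ref{thm:B} the \emph{upper} tail. Uniform versions, which also allow disorder, are Theorems~\ref{thm:lower} and~\ref{thm:upper} below. The range of $s$ is the whole moderate deviations regime: at $s\asymp t^{2/3}$ the height is displaced by a macroscopic amount, and already for the TASEP the monomials in \eqref{eq:TWtails} give way to large deviation rate functions \cite{Joh}.

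The constant $1/12$ has been obtained for determinantal and matrix models, among them geometric last passage percolation \cite{BDMMZ}, the square Laguerre ensemble \cite{DIK}, and, in part of the range, the $\beta$-ensembles \cite{BBBK}; bounds of the right order for the latter go back to \cite{LR}. For the ASEP there are tail bounds without sharp constants \cite{ACG,LS} and an upper tail large deviation principle \cite{DasZhu}. For the stochastic six-vertex model there is, besides \cite{GS}, a lower tail large deviation principle \cite{DLM}.

Much less is known without integrability. Ganguly and Hegde \cite{GH} derived the exponents $3$ and $3/2$ in last passage percolation from unproved hypotheses on curvature and fluctuations. For finite-range exclusion, Quastel and Valk\'o \cite{QV} identified the order of the equilibrium diffusivity in the sense of Laplace transforms. Quastel and Sarkar \cite{QS} introduced a comparison with the TASEP on the fluctuation scale; as restated in \cite{DZ}, for longer jumps it applies to random initial data and to rates that are a perturbation of the TASEP. To our knowledge, Theorem~\ref{thm:A} is the first determination of the lower tail constant for a non-integrable growth model with fixed parameters.

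The difficulty is the size of the probabilities. The event in Theorem~\ref{thm:A} requires fast growth in a whole space-time region, and its probability may be almost as small as $\ee^{-ct^2}$. A comparison with an additive error cannot detect it. Our argument has three ingredients.

The first is an order relation. Configurations reachable from the step are Young diagrams, and the probability $\pi_t(\lambda)$ of seeing the diagram $\lambda$ is a \emph{decreasing} function of $\lambda$. It follows that the process dominates the TASEP, and that adding symmetric stirring at rate $\nu$ can only raise the height.

The second is a multiplicative comparison. After a large but fixed amount of stirring has been added, the entropy that it dissipates pays for replacing long jumps by short ones. Write $\P_\nu$ for the stirred process and $\Q_\nu$ for the stirred TASEP, which is an ASEP. Theorem~\ref{thm:entropic} makes precise the inequality
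\[
\P_\nu(\text{fast growth})\lesssim \Q_\nu(\text{fast growth})^{1-\eps}.
\]
A direct computation with the generators cannot give this. A jump of length $k$ adds $k$ boxes for the price of one clock ring, so very fast bursts of growth really are cheaper with long jumps. We allow the ASEP to buy boxes instantly at a fixed price. We then show, by building a process that trails the assisted one and catches up with it, that this help is almost worthless.

The third ingredient is the identity of Borodin and Olshanski \cite{BO}, whose six-vertex version is the starting point of \cite{GS}. It expresses the $q$-Laplace transform of the ASEP height as a multiplicative statistic of the discrete Laguerre ensemble. We bound this statistic by a power of a gap probability, and estimate the gap probability by a maximum principle for the Painlev\'e V equation.

\section{Statement of precise results}

\subsection{The exclusion process}

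We call $\{x-1,x\}$ the bond $x$. In addition to the jumps governed by $p$, the contents of the two sites of bond $x$ are exchanged at a rate $\omega_x$.

\begin{assumption}\label{ass}
The kernel $p:\Z\setminus\{0\}\to[0,\infty)$ is monotone, is supported in $[-R,R]$, and satisfies $\sum_kkp(k)=1$. The rates $\omega_x$ are arbitrary numbers in $[0,\bar\omega]$.
\end{assumption}

\begin{theorem}[Lower tail]\label{thm:lower}
Under Assumptions~\ref{ass}, for all $\eps,\delta\in(0,1)$ there is $s_0=s_0(\eps,\delta,p,\bar\omega)$ such that
\[
\exp\Big(-(1+\eps)\frac{s^3}{12}\Big)\le \P\big(h_t(x)\ge\HH(t,x)+s\varsigma\big)\le\exp\Big(-(1-\eps)\frac{s^3}{12}\Big)
\]
whenever $|x|\le(1-\delta)t$ and $s_0\le s\le t^{2/3}/s_0$.
\end{theorem}

\begin{theorem}[Upper tail]\label{thm:upper}
With the same hypotheses and quantifiers,
\[
\exp\Big(-(1+\eps)\frac43s^{3/2}\Big)\le \P\big(h_t(x)\le\HH(t,x)-s\varsigma\big)\le\exp\Big(-(1-\eps)\frac43s^{3/2}\Big).
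\]
\end{theorem}

\begin{remark}
We expect both theorems to hold for every irreducible finite-range kernel with positive drift, but we do not prove this. Monotonicity of $p$ enters through Proposition~\ref{prop:order}, on which the rest of the argument depends.
\end{remark}

\subsection{Comparison theorems}

Let $\lambda_i-i$ be the position of the $i$-th particle from the right. This identifies the state space with the set $\Y$ of Young diagrams $\lambda=\{(i,j):1\le j\le\lambda_i\}$, the step being $\emptyset$. We write $h_\lambda(x)=\#\{i:\lambda_i-i\ge x\}$. Inclusion of diagrams is the pointwise order of height functions, and the words \emph{increasing} and \emph{decreasing} refer to this order, in the weak sense.

Let $\msf L$ be the generator of the process, $\msf L_k$ the generator of jumps by $k$ at rate one, and $\msf S=\msf L_1+\msf L_{-1}$. For $\nu\ge0$, and with the process $(\lambda_t)$ started from $\emptyset$, we denote by
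\[
\P_\nu\ \text{ the law with generator }\msf L+\nu\msf S,\qquad \Q_\nu\ \text{ the law with generator }\msf L_1+\nu\msf S.
\]
Thus $\P_0=\P$, $\Q_0$ is the TASEP, and $\Q_\nu$ is the ASEP with rates $\nu+1$ and $\nu$. We write $\Q_\nu[\,\cdot\,]$ for expectations.

\begin{prop}[Stochastic order]\label{prop:order}
For all $t,\nu\ge0$, the function $\lambda\mapsto\P_\nu(\lambda_t=\lambda)$ is decreasing, and for every increasing set $\mcal U\subset\Y$,
\[
\Q_0(\lambda_t\in\mcal U)\le\P(\lambda_t\in\mcal U)\le\P_\nu(\lambda_t\in\mcal U).
\]
\end{prop}

We have two bounds in the other direction. The first one loses a shift of the same size as the logarithm of the probability, so it is sharp only for $s\ll t^{1/6}$.

\begin{prop}[A priori comparison]\label{prop:apriori}
Let $t$ be large, $0\le\nu\le t$ and $\nu'=\nu+(\log t)^{2R^2+1}$. For all $x\in\Z$, $a\in\R$ and $n\ge0$,
\[
\P_\nu\big(h_t(x)\ge a+n+3\log^2t\big)\le(1+t^{-1})\big(\Q_{\nu'}(h_t(x)\ge a)+\ee^{-n}\big)+\ee^{-t^2}.
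\]
\end{prop}

The second one is our main technical result.

\begin{theorem}[Entropic comparison]\label{thm:entropic}
For every $\eps\in(0,\frac12)$ there is $C_\eps\ge1$, depending also on $p$ and $\bar\omega$, with the following property. If $\kappa\in(0,1]$ and $\nu\ge C_\eps/\kappa$, then for all $t>0$, all $\varrho\in\Y$ and all finite $\mcal S\subset\Y$,
\[
\P_\nu\big(\lambda_t\supset\varrho,\ \lambda_t\in\mcal S\big)^{1+\kappa}\le\big(\ee^{-t}|\mcal S|\big)^{\kappa}\ \Q_\nu\big[\ee^{-|\varrho\setminus\lambda_t|}\big]^{(1-\eps)^3}.
\]
\end{theorem}

\subsection{The Laguerre ensembles and their connection to the ASEP}\label{sec:inputs}

Fix integers $x\ge0$ and $N\ge1$, and set
\[
M=N+x,\qquad w(y)=y^x\ee^{-y},\qquad \msf a=(\sqrt M-\sqrt N)^2,\qquad\msf b=(\sqrt M+\sqrt N)^2.
\]
Let $\msf F(r)$ be the probability that $\max_i y_i\le r$ under the density proportional to $\prod_{i<j}(y_i-y_j)^2\prod_iw(y_i)$ on $(0,\infty)^N$. We use three known facts.

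\emph{Johansson's identity and limit theorem} \cite{Joh}, see also \cite{Johnstone}. One has $\Q_0(h_t(x)\ge N)=\msf F(t)$, and if $N\to\infty$ with $M/N$ bounded, then
\begin{equation}\label{eq:LUE}
\msf F(\msf b+r\ell)\to F_{\rm GUE}(r),\qquad \ell:=\msf b^{2/3}(NM)^{-1/6}.
\end{equation}

\emph{The Painlev\'e V equation} \cite{TW94b}, in the form \cite[(2.13a)]{LC}. The function $\sigma(r)=r\msf F'(r)/\msf F(r)$ satisfies
\begin{equation}\label{eq:PV}
(r\sigma'')^2=\big(\sigma-(r-N-M)\sigma'\big)^2+4(\sigma')^2(\sigma-r\sigma'-NM).
\end{equation}

\emph{The Borodin--Olshanski identity} \cite{BO}. Let $\phi_0,\phi_1,\dots$ be the orthonormal polynomials for $w$ on $(0,\infty)$. The discrete Laguerre ensemble $Z$ is the determinantal process on $\Z_{\ge0}$ with kernel $\int_t^\infty\phi_i\phi_jw$. For $\nu,\zeta>0$ and $q=\nu/(\nu+1)$,\footnote{In the introduction of the arXiv version of \cite{BO} the product on the left starts at $i=1$. We only use that the left side of \eqref{eq:BO} is at most the right side, which follows from either indexing.}
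\begin{equation}\label{eq:BO}
\Q_\nu\Big[\prod_{i\ge0}\frac1{1+\zeta q^{h_t(x)+i}}\Big]=\E\prod_{z\in Z}\frac1{1+\zeta q^z}.
\end{equation}

By the \emph{moderate regime} we mean a sequence of parameters with
\begin{equation}\label{eq:regime}
0\le x\le(1-\delta)t,\qquad s\to\infty,\qquad s/t^{2/3}\to0.
\end{equation}

\begin{prop}[Tails of the TASEP]\label{prop:tasep}\hfill
\begin{enumerate}
\item[(i)] For $0\le x\le t$ and $d>0$, $\ \Q_0(h_t(x)\ge\HH(t,x)+d)\le\exp\big(-\frac{d^3}{2(t+d)}\big)$.
\item[(ii)] In the moderate regime, $\log\Q_0(h_t(x)\ge\HH(t,x)+s\varsigma)\sim-s^3/12$.
\item[(iii)] In the moderate regime, $\log\Q_0(h_t(x)\le\HH(t,x)-s\varsigma)\le-(\frac43-o(1))s^{3/2}$.
\end{enumerate}
\end{prop}

Estimates of this kind are known in various ranges \cite{BBBK,DIK,LR}. We include a short proof that covers the range we need.

\begin{prop}[From the ASEP to the TASEP]\label{prop:asep}
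Let $x\ge0$ and $N,D\ge1$ be integers, let $\nu>0$, and suppose that $\theta:=D/(\nu+1)\ge1$. Put
\[
\Pi:=\big(1-(\nu+1)\ee^{-\theta}\big)\,\Q_\nu\big(h_t(x)\ge N+2D\big).
\]
\begin{enumerate}
\item[(i)] $\Pi\le\Q_0(h_t(x)\ge N)+\ee^{-\theta}$.
\item[(ii)] There is an absolute constant $C_0$ such that, if $t\ge2$, $x\le t$, $d:=N-\HH(t,x)\in(0,t]$ and $\Lambda\ge C_0(d^{3/2}N^{-1/2}+\log t)$, then
\[
\Pi\le\Q_0\big(h_t(x)\ge N\big)^{(\min(\Lambda,\theta)-1)/\Lambda}.
\]
\end{enumerate}
\end{prop}

\subsection{Outline of the proof and organization of the paper}

Section~\ref{sec:main} deduces Theorems~\ref{thm:lower} and~\ref{thm:upper} from the results just stated. Sections~\ref{sec:order}, \ref{sec:apriori} and~\ref{sec:entropic} prove the three comparisons, and use none of the facts in Section~\ref{sec:inputs}. Section~\ref{sec:laguerre} treats the Laguerre ensembles, and the appendix counts diagrams.

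Several tools are borrowed. The order-preserving coupling is that of Ferrari, Lebowitz and Speer \cite{FLS}. Interpolation between the semigroups of an exclusion process and of the TASEP is the starting point of \cite{QS}; we exploit the sign of the derivative, as in Slepian's lemma. The decomposition of a long jump is the path used to compare Dirichlet forms in \cite{DS}. Section~\ref{sec:entropic} uses Fleming's logarithmic transformation \cite{FS}, and Section~\ref{sec:laguerre} uses the weighted Bernstein--Walsh argument \cite{ST}.

\subsection{Basic notations}

Constants $c,C>0$ may change from line to line. They may depend on $p$, $\bar\omega$ and $\delta$, and on other parameters only as indicated. In particular they do not depend on $\nu$.

An \emph{edge} is a pair $e=(e_-,e_+)$ of diagrams, where $e_+$ is $e_-$ with one box added. We set $\nabla_eg=g(e_+)-g(e_-)$ and $\langle f,g\rangle=\sum_\lambda f(\lambda)g(\lambda)$, so that
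\begin{equation}\label{eq:forms}
\langle f,\msf L_1g\rangle=\sum_ef(e_-)\nabla_eg,\qquad\langle f,\msf Sg\rangle=-\sum_e\nabla_ef\,\nabla_eg.
\end{equation}

Let $\|\lambda\|$ be the larger of the lengths of the first row and the first column. Each of them grows at rate at most $C(1+\nu)$, by at most $R$ at a time. The Poisson tail bound gives
\begin{equation}\label{eq:width}
\P_\nu(\|\lambda_u\|>W)\le2\big(C(1+\nu)t/W\big)^{W/R},\qquad u\le t.
\end{equation}
The total jump rate into or out of $\lambda$ is at most $C(1+\nu)(1+\|\lambda\|)$. All our test functions are bounded, so \eqref{eq:width} justifies the rearrangements and term-by-term differentiations below.

Transposing diagrams exchanges $h(x)-x^-$ and $h(-x)-(-x)^-$. It preserves $p$ and reflects $\omega$. Hence it suffices to consider $x\ge0$.

\section{Proof of Theorems~\ref{thm:lower} and~\ref{thm:upper}}\label{sec:main}

Arguing by contradiction, it is enough to prove the logarithmic asymptotics along every sequence satisfying \eqref{eq:regime}, with $\omega$ allowed to vary. We may pass to subsequences. We abbreviate $h=h_t(x)$ and $\HH=\HH(t,x)$, and note that $\HH\asymp t$ and $\varsigma\asymp t^{1/3}$.

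\subsection{The lower tail}

\begin{lemma}\label{lem:aseptail}
In the moderate regime, if $\nu\ge1$ and $\nu(s^{3/2}+\log t)=o(st^{1/3})$, then
\[
\Q_\nu(h\ge\HH+s\varsigma)\le\exp\big(-(1-o(1))s^3/12\big).
\]
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:asep}(ii) with $\Lambda=C(s^{3/2}+\log t)$, $D=\lceil(\nu+1)\Lambda\rceil=o(s\varsigma)$ and $N=\lceil\HH+s\varsigma\rceil-2D$. The prefactor in $\Pi$ and the exponent both tend to $1$. Now use Proposition~\ref{prop:tasep}(ii).
\end{proof}

The lower bound in Theorem~\ref{thm:lower} follows from Propositions~\ref{prop:order} and~\ref{prop:tasep}(ii). For the upper bound we distinguish three ranges.

\smallskip
\emph{Small deviations: $s\le t^{0.16}$.} Apply Proposition~\ref{prop:apriori} with $\nu=0$ and $n=s^3$. Since $n+3\log^2t=o(s\varsigma)$, Lemma~\ref{lem:aseptail} gives the claim.

\smallskip
For the other two ranges, fix $\eps\in(0,\frac12)$ and set
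\[
\kappa=t^{-0.05}\ \text{ if }t^{0.16}\le s\le t^{0.34},\qquad\kappa=\eps\ \text{ if }s>t^{0.34},\qquad\nu=C_\eps/\kappa.
\]
In both cases $\nu$ satisfies the hypothesis of Lemma~\ref{lem:aseptail}. Let $a=\lceil\HH+s\varsigma\rceil$, and let $\varrho$ be the rectangle with $a$ rows of length $a+x$. Then $h_\lambda(x)\ge a$ if and only if $\lambda\supset\varrho$. If $h_\lambda(x)=a-k<a$, then $\lambda$ misses a $k\times k$ corner of $\varrho$. Since $s^{3/2}=o(s\varsigma)$,
\[
\Q_\nu\big[\ee^{-|\varrho\setminus\lambda_t|}\big]\le\Q_\nu(h\ge a-s^{3/2})+\ee^{-s^3}\le\exp\big(-(1-o(1))s^3/12\big).
\]
Suppose that we find a finite set $\mcal S$ with
\begin{equation}\label{eq:S}
\P_\nu(\lambda_t\notin\mcal S)\le\ee^{-s^3},\qquad\kappa\big(\log|\mcal S|-t\big)\le o(s^3).
\end{equation}
Then Proposition~\ref{prop:order} and Theorem~\ref{thm:entropic} give
\[
\P(h\ge a)\le\P_\nu(\lambda_t\supset\varrho)\le\ee^{-s^3}+\exp\Big(-\Big(\frac{(1-\eps)^3}{1+\eps}-o(1)\Big)\frac{s^3}{12}\Big).
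\]
As $\eps$ is arbitrary, it only remains to construct $\mcal S$.

\smallskip
\emph{Far deviations: $s>t^{0.34}$.} Take $\mcal S=\{\|\lambda\|\le W\}$ with $W=s^3/\sqrt{\log t}\ge t^{1.01}$. Then $|\mcal S|\le4^W$. Since $\nu$ is constant, \eqref{eq:width} bounds the probability of the complement by $\exp(-cs^3\sqrt{\log t})$. This gives \eqref{eq:S}.

\smallskip
\emph{Intermediate deviations: $t^{0.16}\le s\le t^{0.34}$.} Let $d=st^{0.36}\le t^{0.7}$, and let $\nu'\le2\nu$ be as in Proposition~\ref{prop:apriori}. For an integer $0\le y\le t$, apply Proposition~\ref{prop:asep}(ii) at the point $y$ with $N=\lceil\HH(t,y)+d\rceil$, $D=\lceil d\rceil$ and $\Lambda=Cd$. The exponent there is at least $c/\nu$, so Proposition~\ref{prop:tasep}(i) yields
\[
\Q_{\nu'}\big(h_t(y)\ge\HH(t,y)+4d\big)\le2\exp\Big(-\frac{cd^3}{t\nu}\Big)=2\exp\big(-c\,s^3t^{0.03}/C_\eps\big).
\]
Proposition~\ref{prop:apriori} with $n=2s^3$ then gives
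\[
\P_\nu\big(h_t(y)\ge\HH(t,y)+5d+2s^3\big)\le3\ee^{-2s^3}.
\]
The same bound holds for $-t\le y\le0$ by symmetry. Points with $|y|>t$ are controlled by $y=\pm\lfloor t\rfloor$, because $h_t(y)-y^-$ is nonincreasing as $y$ moves away from $0$. By a union bound and \eqref{eq:width}, the set
\[
\mcal S=\big\{\lambda:\ \|\lambda\|\le t^2,\ h_\lambda\le\HH(t,\cdot)+m\big\},\qquad m=\lceil6d+2s^3\rceil,
\]
satisfies the first condition in \eqref{eq:S}. By Lemma~\ref{lem:count},
\[
\kappa(\log|\mcal S|-t)\le C\kappa m\log t\le C\big(st^{0.31}+s^3t^{-0.05}\big)\log t=o(s^3),
\]
since $s^2\ge t^{0.32}$. This completes the proof of Theorem~\ref{thm:lower}.\qed

\subsection{The upper tail}

The upper bound in Theorem~\ref{thm:upper} follows from Propositions~\ref{prop:order} and~\ref{prop:tasep}(iii).

For the lower bound, combine Proposition~\ref{prop:order}, Proposition~\ref{prop:apriori} with $\nu=0$ and $n=\log t$, and Proposition~\ref{prop:asep}(i) with $D=\lceil(\nu'+1)\log t\rceil$. For $N\asymp t$ they give
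\[
\Q_0(h\ge N)\le\P(h\ge N)\le\Q_0\big(h\ge N-(\log t)^C\big)+o(1).
\]
By \eqref{eq:LUE} and \eqref{eq:dictionary} below, the limit \eqref{eq:TW} therefore holds under $\P$ for each fixed $s$, uniformly in $\omega$ and in $x/t$ in compact subsets of $[0,1)$.

Now fix $r>0$, and set $n=\lceil(s/r)^{3/2}\rceil$, $t_j=jt/n$ and $x_j=\lfloor jx/n\rfloor$. Note that $t/n\to\infty$. Every height function $h$ lies below the translated step $h(x_{j-1})+(\,\cdot-x_{j-1})^-$. Also,
\[
\HH(t/n,x_j-x_{j-1})=\HH/n+O(1),\qquad\varsigma(t/n,x_j-x_{j-1})\sim\varsigma n^{-1/3}.
\]
By Lemma~\ref{lem:coupling} below and the limit just proved, conditionally on the past up to time $t_{j-1}$, the event
\[
h_{t_j}(x_j)-h_{t_{j-1}}(x_{j-1})\le\HH/n-r\varsigma n^{-1/3}
\]
has probability at least $1-F_{\rm GUE}(r)-o(1)$, uniformly in $j$. If all $n$ events occur, then $h\le\HH-r\varsigma n^{2/3}\le\HH-s\varsigma$. Hence
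\[
\liminf s^{-3/2}\log\P(h\le\HH-s\varsigma)\ge r^{-3/2}\log\big(1-F_{\rm GUE}(r)\big).
\]
Let $r\to\infty$ and use \eqref{eq:TWtails}.\qed

\section{Monotonicity and an interpolation formula}\label{sec:order}

In the next lemma a height function is any $h:\Z\to\Z$ whose occupation variables $\eta_y=h(y)-h(y+1)$ lie in $\{0,1\}$, equal $1$ far to the left, and equal $0$ far to the right. A jump between $y<z$ changes $h$ by $\pm1$ on $(y,z]$.

A \emph{right ring} at bond $x$ turns the pattern $10$ on that bond into $01$, and a \emph{left ring} does the opposite. They act by
\begin{equation}\label{eq:rings}
h(x)\mapsto\min\big(h(x-1),h(x+1)+1\big),\qquad h(x)\mapsto\max\big(h(x-1)-1,h(x+1)\big).
\end{equation}
Both maps preserve order and are $1$-Lipschitz in the supremum norm.

\begin{lemma}[cf.\ \cite{FLS}]\label{lem:coupling}
For a monotone finite-range kernel with any drift, and any bounded $\omega$, two copies of the process started from $h\le h'$ can be coupled so that the order persists.
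\end{lemma}

\begin{proof}
The exchanges are generated by right and left rings at rates $\omega_x$, which we share between the copies.

For the jumps, put $\bar h(z)=h(z)+z$. Label a particle at $y$ by $h(y)$ and a hole at $z$ by $\bar h(z)$. Jumps of the two copies that have the same direction and the same two labels are performed together at the smaller of their rates.

A right jump of $h$ from $y$ to $z$ can break the order only if $h(x)=h'(x)$ for some $x\in(y,z]$. Let $i,j$ be its labels. Then
\[
h'(y)\ge i>h'(x),\qquad\bar h'(x)\le j<\bar h'(z+1).
\]
So in $h'$ the particle $i$ is at some $y'\in[y,x)$ and the hole $j$ is at some $z'\in[x,z]$. Since $p(z'-y')\ge p(z-y)$, the jump of $h$ is accompanied by this jump of $h'$, which raises $h'$ at every such $x$.

In the same way, a left jump of $h'$ across a contact point is accompanied by a left jump of $h$ that is no longer and that crosses the same contact points. No other move can break the order.
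\end{proof}

\begin{lemma}\label{lem:chains}
To each right jump $\lambda^0\to\lambda^k$ of length $k$ one can attach a \emph{chain} of edges $\lambda^0\subset\lambda^1\subset\dots\subset\lambda^k$ in such a way that every edge belongs to exactly $k$ chains of length $k$.
\end{lemma}

\begin{proof}
On its window of $k+1$ sites the jump reads $1\,\mathbf m\,0\to0\,\mathbf m\,1$ for some word $\mathbf m$. Move the initial $1$ to the right end by adjacent transpositions, reaching $\mathbf m\,0\,1$. Then move this $0$ to the left end. Discard the transpositions of equal letters. There remain $k$ steps, each of the form $10\to01$.

Consider an edge whose lower configuration reads $\mathbf m'\,\underline{10}\,\mathbf m''$ on the window. If $\mathbf m''$ is empty or ends in $0$, it occurs only in the first phase, for the unique $\mathbf m$ with $\mathbf m0=\mathbf m'0\mathbf m''$. If $\mathbf m''$ ends in $1$, it occurs only in the second phase, for the unique $\mathbf m$ with $\mathbf m1=\mathbf m'1\mathbf m''$. So it is used exactly once for each of the $k$ windows containing its bond.
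\end{proof}

Write $f_i=f(\lambda^i)$ along a chain. Left jumps are right jumps reversed, and $\sum_{k>0}k(p(k)-p(-k))=1$. Hence Lemma~\ref{lem:chains} and \eqref{eq:forms} give
\[
\langle f,(\msf L-\msf L_1)g\rangle=\sum_{\text{chains}}\sum_{i=1}^k\big[p(k)(f_0-f_{i-1})+p(-k)(f_{i-1}-f_k)\big](g_i-g_{i-1})-\sum_e\omega_e\nabla_ef\,\nabla_eg.
\]
Here and below chains have length $k\le R$, and $\omega_e$ is the rate of the bond of $e$. If $f$ is decreasing and $g$ is increasing, every term is nonnegative, and
\begin{equation}\label{eq:sign}
0\le\langle f,(\msf L-\msf L_1)g\rangle\le C\sum_{\text{chains}}(f_0-f_k)(g_k-g_0),\qquad\langle f,\msf Sg\rangle\ge0.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
Let $\msf r(\lambda,\mu)$ be the jump rates of $\msf L+\nu\msf S$, and let $\pi_t(\lambda)=\P_\nu(\lambda_t=\lambda)$. For every $\lambda$,
\begin{equation}\label{eq:balance}
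\sum_\mu\msf r(\lambda,\mu)-\sum_\mu\msf r(\mu,\lambda)=\sum_kp(k)\sum_y(\eta_y-\eta_{y+k})=\sum_kkp(k)=1.
\end{equation}
Let $\widehat\P_\lambda$ be the law, started from $\lambda$, of the chain with the transposed rates. This is the exclusion process with kernel $p(-\,\cdot\,)$ and the same stirring. Reversing each trajectory and using \eqref{eq:balance} in its holding times, we get
\[
\pi_t(\lambda)=\ee^{-t}\,\widehat\P_\lambda(\lambda_t=\emptyset).
\]
Since $\emptyset$ is the smallest diagram, Lemma~\ref{lem:coupling} shows that $\pi_t$ is decreasing.

Let $\msf G$ be $\msf L_1$ or $\msf L$, and put $g_u=\ee^{(t-u)\msf G}\mathbf 1_{\mcal U}$. This function is increasing by Lemma~\ref{lem:coupling}. By \eqref{eq:sign},
\[
\frac{\dd}{\dd u}\langle\pi_u,g_u\rangle=\langle\pi_u,(\msf L+\nu\msf S-\msf G)g_u\rangle\ge0.
\]
Integrating over $[0,t]$ gives the first inequality when $\nu=0$ and $\msf G=\msf L_1$, and the second when $\msf G=\msf L$.
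\end{proof}

\section{A priori estimates}\label{sec:apriori}

Write $e\sim e'$ if some window of $R+1$ consecutive sites contains the bonds of both edges, and the four configurations agree outside it. Each edge is related to at most $C$ others. Call $g:\Y\to(0,1]$ \emph{admissible} if it is increasing and $g(\mu)\le\exp(\sup|h_\mu-h_\lambda|)\,g(\lambda)$ for all $\lambda,\mu$.

\begin{lemma}[Harnack inequality for gradients]\label{lem:harnack}
Let $\nu\ge1$, $\tau=1/(200\nu)$ and $u\ge\tau$. Let $g$ be admissible and $g_u=\ee^{u(\msf L_1+\nu\msf S)}g$. For $e\sim e'$ and $k\ge1$,
\[
\nabla_{e'}g_u\le Ck^{R^2}\,\nabla_eg_u+C\ee^{-k}g_u(e_-).
\]
\end{lemma}

\begin{proof}
Construct the ASEP from right rings at rate $\nu+1$ and left rings at rate $\nu$. By \eqref{eq:rings}, $g_u$ is admissible. Let $I$ be the set of the $R$ bonds in the window.

We first find a sequence $\mathbf v$ of at most $R^2$ rings in $I$ that maps the pair $(e_-,e_+)$ to $(e'_-,e'_+)$. Encode a pair by a word in the letters $0,1,A,B$. The letter $A$ marks the site occupied only in the lower configuration, and $B$ the site occupied only in the upper one. Any two distinct adjacent letters, other than $A$ and $B$, are exchanged by one of the two rings at their bond. The words of $e$ and $e'$ contain the same letters, with $A$ before $B$. So at most $\binom{R+1}2$ such exchanges lead from one to the other.

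Let $J\supset I$ be the largest interval of bonds such that each bond of $J\setminus I$ rings during $[0,\tau]$. Let $\mathbf u$ be the chronological sequence of the rings in $J$ during $[0,\tau]$. A given possible value of $(J,\mathbf u)$ has probability $z_J\,\mathrm{wt}(\mathbf u)$. Here $z_J$ is the probability that $J$ and its two neighbouring bonds are silent during $[0,\tau]$, and $\mathrm{wt}(\mathbf u)$ is $\tau^{|\mathbf u|}/|\mathbf u|!$ times the product of the rates of the rings in $\mathbf u$.

Let $g^J(\lambda)$ be the expectation of $g(\lambda_u)$, started from $\lambda$ and conditioned on this silence. The rings of $\mathbf u$ commute with all other rings in $[0,\tau]$, so
\[
g_u(\lambda)=\sum_{J,\mathbf u}z_J\,\mathrm{wt}(\mathbf u)\,g^J(\mathbf u\lambda).
\]
Each $g^J$ is admissible, and $z_Jg^J\le g_u$.

If $|\mathbf u|=j$, then $|J|\le R+j$, and there are at most $(j+1)^2$ choices of $J$. So these terms add up to at most
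\[
(j+1)^2\,\frac{(3\nu\tau(R+j))^j}{j!}\,\ee^jg_u(\lambda)\le(j+1)^2\ee^R\Big(\frac{3\ee^2}{200}\Big)^jg_u(\lambda)\le C\ee^{-j}g_u(\lambda).
\]
Thus the terms with $|\mathbf u|>k$ contribute at most $C\ee^{-k}g_u(e'_+)\le C\ee^{-k}g_u(e_-)$ to $\nabla_{e'}g_u$.

If $|\mathbf u|\le k$, let $\mathbf u'$ be $\mathbf v$ followed by $\mathbf u$. The pair $(J,\mathbf u')$ is again a possible value, the map $\mathbf u\mapsto\mathbf u'$ is injective, and
\[
\mathbf u'e_\pm=\mathbf ue'_\pm,\qquad\mathrm{wt}(\mathbf u')\ge\big(200(k+R^2)\big)^{-R^2}\mathrm{wt}(\mathbf u).
\]
All terms in the expansion of $\nabla_eg_u$ are nonnegative. Hence the terms with $|\mathbf u|\le k$ contribute at most $Ck^{R^2}\nabla_eg_u$ to $\nabla_{e'}g_u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Let $k=\lceil\log^2t\rceil$ and $g(\lambda)=\min(1,\ee^{h_\lambda(x)-a-n-k})$, which is admissible. Define $\tau$ and $g_u$ as in Lemma~\ref{lem:harnack}, with $\nu'$ in place of $\nu$. Let $\pi_u$ be the law of $\lambda_u$ under $\P_\nu$, and set $\tilde g=g_{t-u+\tau}$ and $\Phi(u)=\langle\pi_u,\tilde g\rangle$. Any two edges of a chain are related by $\sim$, so \eqref{eq:sign} gives
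\[
\Phi'(u)\le C\sum_{e\sim e'}|\nabla_e\pi_u|\,\nabla_{e'}\tilde g-(\nu'-\nu)\sum_e|\nabla_e\pi_u|\,\nabla_e\tilde g.
\]
Insert Lemma~\ref{lem:harnack}. For large $t$ the first term of the lemma is absorbed by the negative sum. We have $|\nabla_e\pi_u|\le\pi_u(e_-)$, and $\lambda$ has at most $1+\|\lambda\|$ addable boxes. Using \eqref{eq:width}, we obtain
\[
\Phi'(u)\le C\ee^{-k}\sum_\lambda(1+\|\lambda\|)\pi_u(\lambda)\tilde g(\lambda)\le C\ee^{-k}\big(t^3\Phi(u)+\ee^{-2t^2}\big).
\]
By Gronwall's inequality, $\Phi(t)\le(1+t^{-2})\Phi(0)+\ee^{-2t^2}$.

Now $\Phi(t)$ and $\Phi(0)$ are the expectations of $g_\tau(\lambda_t)$ under $\P_\nu$ and $\Q_{\nu'}$. During time $\tau$, the change of $h(x)$ is bounded by a Poisson variable of mean at most $1$. So $g_\tau(\lambda)\ge1-t^{-2}$ if $h_\lambda(x)\ge a+n+2k$, while $g_\tau(\lambda)\le\ee^{-n}$ if $h_\lambda(x)<a$. The proposition follows.
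\end{proof}

\section{The entropic comparison}\label{sec:entropic}

We prove Theorem~\ref{thm:entropic}. Put $\Psi(\lambda)=|\varrho\setminus\lambda|$ and $\msf B=\msf L_1+\nu\msf S$. Choose $Y\ge\ee$, depending only on $\eps$, so large that
\begin{equation}\label{eq:Y}
K:=32Y/\eps\qquad\text{satisfies}\qquad1+\log K\le\frac{\log Y}{1-\eps}.
\end{equation}

\subsection{The assisted ASEP}

By the \emph{tilts} of a positive function $g$ we mean the ratios $g(e_+)/g(e_-)$. For increasing $g$ with values in $[\ee^{-|\varrho|},1]$, define
\[
\msf Mg(\lambda)=\max_{\mu\supset\lambda}\,Y^{-|\mu\setminus\lambda|}g(\mu).
\]
Then $g\le\msf Mg\le1$, and the tilts of $\msf Mg$ are at most $Y$. The function $\msf Mg$ is also increasing: if $\mu$ is optimal for $\lambda\subset\lambda'$, use $\mu\cup\lambda'$ for $\lambda'$.

Take a grid $0=u_0<\dots<u_n=t$ with mesh at most $\ee^{-|\varrho|}/(9\nu)$. Define $g_u$ backwards in time by $g_t=\ee^{-\Psi}$ and
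\[
g_u=\ee^{(u_{j+1}-u)\msf B}g_{u_{j+1}}\quad\text{for }u_j<u\le u_{j+1},\qquad g_{u_j}=\msf Mg_{u_j+}.
\]
All these functions are increasing, with values in $[\ee^{-|\varrho|},1]$.

At the grid times the tilts are at most $Y$. Under common rings, an edge remains an edge until its bond or an adjacent bond rings. Within one grid interval this has probability at most $\ee^{-|\varrho|}$. Therefore
\begin{equation}\label{eq:tilts}
g_u(e_-)\le g_u(e_+)\le Yg_u(e_-)+\ee^{-|\varrho|}\le2Yg_u(e_-)\qquad\text{for all }u\text{ and }e.
\end{equation}

Let $\pi_u$ be the law of $\lambda_u$ under $\P_\nu$. In the next two subsections we prove that
\begin{equation}\label{eq:two}
\ee^{\kappa t}\sum_{\lambda\supset\varrho}\pi_t(\lambda)^{1+\kappa}\le g_0(\emptyset)^{1-\eps}\qquad\text{and}\qquad g_0(\emptyset)\le\Q_\nu\big[\ee^{-\Psi(\lambda_t)}\big]^{(1-\eps)^2}.
\end{equation}
The theorem follows, because H\"older's inequality gives
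\[
\P_\nu(\lambda_t\supset\varrho,\ \lambda_t\in\mcal S)^{1+\kappa}\le|\mcal S|^\kappa\sum_{\lambda\supset\varrho}\pi_t(\lambda)^{1+\kappa}.
\]

\subsection{Dissipation}

Let $F=\pi_u^{1+\kappa}$ and $G=g_u^{1-\eps}$. For $u>0$ write
\[
F(e_+)=(1-\alpha_e)F(e_-),\qquad G(e_+)=(1+\beta_e)G(e_-).
\]
By Proposition~\ref{prop:order} and \eqref{eq:tilts}, $0\le\alpha_e\le1$ and $0\le\beta_e\le2Y$.

By \eqref{eq:balance}, $\partial_u\pi(\lambda)=\sum_\mu\msf r(\mu,\lambda)(\pi(\mu)-\pi(\lambda))-\pi(\lambda)$. Between grid times, with $*$ denoting the adjoint for $\langle\cdot,\cdot\rangle$, it follows that
\[
\partial_uF=(\msf L+\nu\msf S)^*F-\kappa F-\Gamma_F,\qquad\partial_uG=-\msf BG-\Gamma_G,
\]
where, with $\msf r_{\msf B}$ the rates of $\msf B$,
\begin{align*}
\Gamma_F(\lambda)&=\sum_\mu\msf r(\mu,\lambda)\big[F(\mu)-F(\lambda)-(1+\kappa)\pi(\lambda)^\kappa(\pi(\mu)-\pi(\lambda))\big],\\
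\Gamma_G(\lambda)&=\sum_\mu\msf r_{\msf B}(\lambda,\mu)\big[(1-\eps)g(\lambda)^{-\eps}(g(\mu)-g(\lambda))-G(\mu)+G(\lambda)\big].
\end{align*}
All brackets are nonnegative, by convexity and concavity respectively. Keep only the terms in which $(\lambda,\mu)$ is an edge; their rates are at least $\nu$. Taylor's formula gives
\begin{align*}
(1-z)^{1+\kappa}-1+(1+\kappa)z&\ge\kappa z^2/2&&(0\le z\le1),\\
1+(1-\eps)z-(1+z)^{1-\eps}&\ge c_\eps z^2&&(0\le z\le2Y).
\end{align*}
In the first line $\alpha_e\le2z$, and in the second $\beta_e\le z$. Hence, with a new $c_\eps>0$,
\begin{equation}\label{eq:diss}
\langle\Gamma_F,G\rangle+\langle F,\Gamma_G\rangle\ge c_\eps\kappa\nu\,\mcal D,\qquad\mcal D:=\sum_eF(e_-)G(e_-)(\alpha_e^2+\beta_e^2).
\end{equation}

We claim that along every chain
\begin{equation}\label{eq:cross}
(F_0-F_k)(G_k-G_0)\le C'_\eps\sum_{i=1}^kF_{i-1}G_{i-1}(\alpha_i^2+\beta_i^2).
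\end{equation}
Suppose first that all $\alpha_i\le\frac12$. The left side is at most $(2Y)^RF_0G_0(\sum\alpha_i)(\sum\beta_i)$, and $F_0G_0\le2^RF_{i-1}G_{i-1}$ for every $i$. Otherwise let $i$ be the first index with $\alpha_i>\frac12$. Then the left side is at most $(2Y)^RF_0G_0\le4(4Y)^RF_{i-1}G_{i-1}\alpha_i^2$. This proves the claim.

By \eqref{eq:sign}, \eqref{eq:cross} and Lemma~\ref{lem:chains}, $\langle F,(\msf L-\msf L_1)G\rangle\le C''_\eps\mcal D$. Together with \eqref{eq:diss} this gives
\[
\frac{\dd}{\dd u}\langle F,G\rangle\le-\kappa\langle F,G\rangle+(C''_\eps-c_\eps\kappa\nu)\mcal D\le-\kappa\langle F,G\rangle,
\]
provided that $\kappa\nu\ge C_\eps:=1+C''_\eps/c_\eps$. At a grid time, $G$ can only jump down. Thus $\ee^{\kappa u}\langle F,G\rangle$ is nonincreasing on $[0,t]$, which implies the first inequality in \eqref{eq:two}.

\subsection{Removing the assistance}

Let $\ent(\chi)=\chi\log\chi-\chi+1$. Suppose a process makes each ASEP transition at its ASEP rate times a predictable factor $\chi$. We call $\E\int_0^t\sum\msf r_{\msf B}\ent(\chi)\,\dd u$ its \emph{cost}, where the sum is over the transitions currently available.

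\smallskip
\emph{Step 1. The leader.} Define a right-continuous process $\mu_u$ from $\mu_{0-}=\emptyset$ as follows. At each grid time $u_j<t$ it jumps to a maximizer in the definition of $\msf Mg_{u_j+}$. Between grid times it moves from $\mu$ to $\mu'$ at rate $\msf r_{\msf B}(\mu,\mu')g_u(\mu')/g_u(\mu)$. After time $t$ it is frozen.

Let $\mcal I$ be the expected number of boxes added at grid times, and $\mcal E$ the cost of the remaining moves. Between grid times the drift of $\log g_u(\mu_u)$ is $\sum\msf r_{\msf B}\ent(\chi)$. So Dynkin's formula gives
\begin{equation}\label{eq:leader}
-\log g_0(\emptyset)=\E\Psi(\mu_t)+\mcal E+\mcal I\log Y.
\end{equation}

\smallskip
\emph{Step 2. The follower.} Attach to each box an independent Poisson clock of rate $K'=K(\nu+1)$. Define $\xi_u\subset\mu_u$, with $\xi_0=\emptyset$, by three rules.
\begin{itemize}
\item When $\mu$ adds a box between grid times, $\xi$ adds it too if it is addable for $\xi$.
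\item When $\mu$ removes a box that belongs to $\xi$, $\xi$ removes it too.
\item When the clock of a box of $\mu$ rings, $\xi$ adds this box if it is addable for $\xi$.
\end{itemize}
We call $\mu_u\setminus\xi_u$ the \emph{lag}. Let $\mcal A$ be the expected number of entries of boxes into the lag during $[0,t]$, counted with multiplicity. It is finite, since the tilts are bounded and at most $|\varrho|$ boxes are added at each grid time.

The follower moves one box at a time, with predictable rates, and we now bound its cost. Let $\mcal C_u$ be the number of boxes of $\mu_u$ that are addable for $\xi_u$. These boxes have factor $K$. Every other addable box of $\xi$ is addable for $\mu$, and has the same factor for both processes. The same is true of every box that is removable for both.

A box $(i,j)$ that is removable for $\xi$ but not for $\mu$ has factor $0$. In that case $(i,j+1)$ or $(i+1,j)$ is in the lag. So column $j+1$ or row $i+1$ contains a box counted by $\mcal C_u$. Hence there are at most $2\mcal C_u$ boxes with factor $0$.

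Since $(\nu+1)\ent(K)+2\nu\ent(0)\le K'\log K$, the cost of the follower is at most
\begin{equation}\label{eq:followercost}
\mcal E+\log K\cdot\E\int_0^tK'\mcal C_u\,\dd u\le\mcal E+\mcal A\log K.
\end{equation}
Indeed, the last expectation counts the moves made by the third rule, and each of them takes a box out of the lag.

\smallskip
\emph{Step 3. The lag does not multiply.} We prove that
\begin{equation}\label{eq:A}
\mcal A\le\mcal I/(1-\eps).
\end{equation}
Let $\mcal R_u$ be the number of removable boxes of $\mu_u$ that lie in the lag. Between grid times, a box $(i,j)$ can enter the lag only if it is addable for $\mu$ but not for $\xi$. Then $(i-1,j)$ or $(i,j-1)$ is in the lag. So the last box of row $i-1$ or of column $j-1$ of $\mu$ is counted by $\mcal R_u$. Thus at most $2\mcal R_u$ boxes can enter, and by \eqref{eq:tilts},
\begin{equation}\label{eq:A1}
\mcal A\le\mcal I+4Y(\nu+1)\,\E\int_0^t\mcal R_u\,\dd u.
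\end{equation}

For each box counted by $\mcal R_u$, declare its row \emph{active} if this row contains at least as many lag boxes as its column. Otherwise declare its column active. Then $\mcal R_u$ is the number of active rows plus the number of active columns.

Fix a row, and let $\tau$ be a stopping time at which it is active. Let $\msf z$ be its last box, and mark its $m$ lag boxes. Order boxes coordinatewise. At time $\tau$, all lag boxes below $\msf z$ lie in the $m\times m$ square whose largest box is $\msf z$. Let $\Sigma$ be the part of this square inside the quadrant.

For $\msf y\in\Sigma$, define $T(\msf y)$ recursively as the first ring of the clock of $\msf y$ after $\tau$ and after all $T(\msf y')$ with $\msf y'\in\Sigma$, $\msf y'<\msf y$. These are last passage times with exponential weights of mean $1/K'$. By superadditivity and Rost's theorem \cite{Rost}, the mean passage time of an $m\times m$ square with mean-one weights is at most $4m$. So the conditional expectation of $T(\msf z)-\tau$, given the past up to $\tau$, is at most $4m/K'$.

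Every marked box $\msf y$ leaves the lag at some time in $(\tau,T(\msf z)]$. For suppose it does not. Then $\msf y$ stays in $\mu$, so no box below it is removed from $\mu$, and hence none is removed from $\xi$. By induction, each $\msf y'\le\msf y$ in $\Sigma$ belongs to $\xi$ at time $T(\msf y')$. Taking $\msf y'=\msf y$ gives a contradiction.

Call $[\tau,T(\msf z)]$ an episode. Start the first episode when the row first becomes active, and each later one at the first active time from the end of the previous one. The episodes that start by time $t$ cover all active times in $[0,t]$. Charge each marked box to its latest entry into the lag. By the previous paragraph no entry is charged twice. So the expected active time of the row is at most $4/K'$ times the expected number of entries in that row.

Summing over rows, and doing the same for columns, gives $\E\int_0^t\mcal R_u\,\dd u\le8\mcal A/K'$. By \eqref{eq:A1} and \eqref{eq:Y}, $\mcal A\le\mcal I+\eps\mcal A$. This is \eqref{eq:A}.

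\smallskip
\emph{Step 4. Conclusion.} Let $V_u=\log(\ee^{(t-u)\msf B}\ee^{-\Psi})$. Let $z$ denote the increment of $V_u$ along a transition. The drift of $V_u(\xi_u)$ is
\[
\sum\msf r_{\msf B}\,(\chi z-\ee^z+1)\le\sum\msf r_{\msf B}\ent(\chi).
\]
So $-V_0(\emptyset)$ is at most $\E\Psi(\xi_t)$ plus the cost of the follower. Also $\E\Psi(\xi_t)\le\E\Psi(\mu_t)+\mcal A$. By \eqref{eq:followercost}, \eqref{eq:A}, \eqref{eq:Y} and \eqref{eq:leader},
\[
-\log\Q_\nu\big[\ee^{-\Psi(\lambda_t)}\big]\le\E\Psi(\mu_t)+\mcal E+\mcal A(1+\log K)\le-\frac{\log g_0(\emptyset)}{(1-\eps)^2}.
\]
This is the second inequality in \eqref{eq:two}, and Theorem~\ref{thm:entropic} is proved.\qed

\section{Asymptotic analysis of the Laguerre ensembles}\label{sec:laguerre}

We keep the notation of Section~\ref{sec:inputs}. For $0\le x\le t$ one has
\begin{equation}\label{eq:edge}
\big(\sqrt{\HH}+\sqrt{\HH+x}\big)^2=t,\qquad\frac{\dd}{\dd n}\big(\sqrt n+\sqrt{n+x}\big)^2=\frac{(\sqrt n+\sqrt{n+x})^2}{\sqrt{n(n+x)}}\ge4,
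\end{equation}
where $\HH=\HH(t,x)$. If $x\le(1-\delta)t$ and $N=\HH+s\varsigma+O(1)$ with $|s|=o(t^{2/3})$, then $\sqrt{NM}\sim(t^2-x^2)/(4t)$, and \eqref{eq:edge} gives
\begin{equation}\label{eq:dictionary}
\msf b-t=(1+o(1))s\ell+O(1).
\end{equation}

\subsection{A maximum principle for Painlev\'e V}

Set $v=-\sigma'$ and $B_\pm(v)=(\sqrt{M-v}\pm\sqrt{N-v})^2$.

\begin{lemma}\label{lem:PV}
For all $r>0$ one has $0<v(r)<N$ and
\begin{equation}\label{eq:factor}
(rv')^2=\big(\sigma+v(r-B_+(v))\big)\big(\sigma+v(r-B_-(v))\big),
\end{equation}
with both factors nonnegative. Moreover,
\begin{equation}\label{eq:maxpr}
\sigma(r)\ge v_0\big(B_+(v_0)-r\big)\qquad\text{for all }r>0\text{ and }v_0\in(0,N).
\end{equation}
\end{lemma}

\begin{proof}
Rescaling the integral that defines $\msf F(r)$ to $[0,1]^N$ shows that
\[
\sigma(r)=NM-\E\Big[\sum_iy_i\ \Big|\ \max_iy_i\le r\Big].
\]
In particular $\sigma(0+)=NM$ and $\sigma(\infty)=0$.

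Let $P_n$ be the monic orthogonal polynomials for $w$ on $[0,r]$, and let $\msf n=\int_0^rP_{N-1}^2w$. By Heine's formula, the subleading coefficient of $P_N$ is $\sigma-NM$. Differentiating $\int_0^rP_NP_{N-1}w=0$ in $r$ gives $v\,\msf n=(P_NP_{N-1}w)(r)$. This is positive, because all zeros lie in $(0,r)$.

Next integrate $(P_NP_{N-1}w)'$ over $[0,r]$. For $x=0$ we get $(v-N)\msf n=P_N(0)P_{N-1}(0)<0$. For $x\ge1$, orthogonality gives
\[
(v-N)\msf n=x\int_0^rP_NP_{N-1}\frac wy\,\dd y=x\,\frac{P_{N-1}(0)}{P_N(0)}\int_0^rP_N^2\,\frac wy\,\dd y<0.
\]

Equation \eqref{eq:factor} is a rearrangement of \eqref{eq:PV}. Its second factor is strictly larger than the first, and their product is nonnegative. So the closed set where the first is nonnegative and the closed set where the second is nonpositive partition $(0,\infty)$. The former contains $(\msf b,\infty)$, hence it is all of $(0,\infty)$.

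Finally let $\varphi(r)=\sigma(r)-v_0(B_+(v_0)-r)$. Then $\varphi(\infty)=\infty$. Also $\varphi(0+)\ge0$, since $v_0B_+(v_0)\le NM$ by the Cauchy--Schwarz inequality. At a critical point $v=v_0$, so $\varphi$ equals the first factor in \eqref{eq:factor}. Therefore $\varphi\ge0$ everywhere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tasep}]
(i) Take $N=\lceil\HH+d\rceil$ and $v_0=d/2$. By \eqref{eq:edge}, $B_+(v_0)\ge t+2d$. So \eqref{eq:maxpr} gives $\sigma\ge d^2/2$ on $[t,t+d]$. Now use $-\log\msf F(t)=\int_t^\infty\sigma(r)\,\dd r/r$.

(ii) Take $N=\lceil\HH+s\varsigma\rceil$, $\Delta=\msf b-t=o(t)$ and $\gamma=\msf b/\sqrt{NM}\asymp1$. Note that $\gamma\msf b=\ell^3$. The function $B_+$ is concave, and $B_+(v)=\msf b-\gamma v+O(v^2/t)$ for $v\le N/2$. Choosing $v_0=y/(2\gamma)$ in \eqref{eq:maxpr} gives
\begin{equation}\label{eq:siglow}
\sigma(\msf b-y)\ge(1-o(1))\frac{y^2}{4\gamma},\qquad0<y\le\Delta.
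\end{equation}

For the reverse bound fix $\eps\in(0,1)$, and suppose that $\sigma(\msf b-y)\ge(1+\eps)^3y^2/(4\gamma)$ for some $y\in(0,\Delta]$. Put $\bar y=(1+\eps)y$. Since $\sigma$ is decreasing, on $[\msf b-\bar y,\msf b-y]$ the first factor in \eqref{eq:factor} is at least
\[
(1+\eps)\frac{\bar y^2}{4\gamma}-v\bar y+\gamma v^2\ge c_\eps(y^2+v^2).
\]
Since $B_-\le x$, the second factor is at least $v(r-x)\ge ctv$. So on this interval $v'$ has a constant sign, and $|v'|\ge c_\eps\sqrt{v(y^2+v^2)/t}$. Because $v$ stays positive,
\[
\eps y\le C_\eps\sqrt t\int_0^\infty\frac{\dd v}{\sqrt{v(y^2+v^2)}}\le C_\eps\sqrt{t/y},
\]
that is, $y\le C_\eps t^{1/3}$. Using the monotonicity of $\sigma$ once more,
\begin{equation}\label{eq:sigup}
\sigma(\msf b-y)\le(1+\eps)^3\frac{y^2}{4\gamma}+C_\eps t^{2/3},\qquad0<y\le\Delta.
\end{equation}
By \eqref{eq:LUE}, $\log\msf F(\msf b)=O(1)$. Integrating \eqref{eq:siglow} and \eqref{eq:sigup}, and using \eqref{eq:dictionary}, we find
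\[
-\log\msf F(t)\sim\frac{\Delta^3}{12\gamma\msf b}\sim\frac{s^3}{12}.
\]

(iii) Take $N=\lfloor\HH-s\varsigma\rfloor+1$, so that the probability equals $1-\msf F(t)$. For $r>\msf b$ we have $(r-B_+)(r-B_-)\ge(r-\msf a)(r-\msf b)$. Thus \eqref{eq:factor} gives
\[
|v'|\ge\psi v,\qquad\psi(r):=\sqrt{(1-\msf a/r)(1-\msf b/r)}.
\]
As $v$ is bounded, $v'$ must be negative. As $\psi$ is increasing, $v(r+t-\msf b)\le\ee^{-I}v(r)$ for $r\ge\msf b$, where $I=\int_{\msf b}^t\psi$. Integrating twice from infinity,
\[
1-\msf F(t)\le-\log\msf F(t)\le-\ee^{-I}\log\msf F(\msf b)\le C\ee^{-I}.
\]
Finally, $\msf b-\msf a=4\sqrt{NM}$ gives $I\sim\frac43((t-\msf b)/\ell)^{3/2}\sim\frac43s^{3/2}$.
\end{proof}

\subsection{The multiplicative statistic}

In this subsection the constants are absolute.

\begin{lemma}\label{lem:BW}
Let $t\ge2$, $0\le x\le t$ and $d=N-\HH(t,x)\in(0,t]$. Every real polynomial $P$ of degree less than $N$ satisfies
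\[
\int_t^\infty P^2w\le Ct^3\exp\big(Cd^{3/2}N^{-1/2}\big)\int_0^tP^2w.
\]
\end{lemma}

\begin{proof}
Let $\Delta=\msf b-t>0$. From \eqref{eq:edge} and $\HH+x\ge t/4$ we get
\[
\msf b\le Ct,\qquad\Delta\le Cd\sqrt{t/N},\qquad\msf b-\msf a\le C\sqrt{Nt}.
\]
Moreover $t-\msf a\ge c(\msf b-\msf a)\ge c\Delta$. For $x\le t/2$ this follows from $\msf a\le x$. For $x\ge t/2$ it follows from $x-\msf a=2x\sqrt{N/\msf b}$.

Define
\[
Q(z)=-\frac12(z-\msf a)(z-\msf b)-\frac\Delta4(z-\msf a)+\frac{\msf a}4(\sqrt{\msf b}-\sqrt t)^2,\qquad\Theta(z)=\operatorname{Re}\int_t^z\frac{Q(y)\,\dd y}{y\sqrt{(y-\msf a)(y-t)}},
\]
where the root is analytic off $[\msf a,t]$ and behaves like $y$ at infinity. The integrand is $-\frac12+(N+\frac x2)y^{-1}+O(y^{-2})$ at infinity. For $x>0$ it has residue $x/2$ at $0$, because $\sqrt{\msf{ab}}=x$. Its boundary values on $(\msf a,t)$ are imaginary. Hence $\Theta$ is single-valued and vanishes on $[\msf a,t]$.

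It follows that $\log|P|+\frac12\log|w|-\Theta$ is subharmonic off $[\msf a,t]$, and tends to $-\infty$ at infinity. By the maximum principle,
\[
P(y)^2w(y)\le\ee^{2\Theta(y)}\max_{[0,t]}P^2w,\qquad y\ge t.
\]

The constant term displayed last in $Q$ is at most $\Delta^2/16$. So for $y>t$ we have $Q(y)\le\frac12(y-\msf a)(t+C\Delta-y)$, and
\[
\Theta'(y)\le\frac{\sqrt{y-\msf a}}{2y}\cdot\frac{t+C\Delta-y}{\sqrt{y-t}}.
\]
Therefore $\Theta\le C\Delta^{3/2}\sqrt{\msf b-\msf a}/t\le Cd^{3/2}N^{-1/2}$ on $[t,\infty)$, and $\Theta'\le-\frac14$ on $[Ct,\infty)$.

It remains to bound the maximum. On an interval of length one, a polynomial of degree $n$ is bounded by $C(n+1)^2$ times its $L^1$ norm, by Markov's inequality. Apply this to $P^2y^x$, which has degree at most $Ct$. Since $\ee^{-y}$ varies by a bounded factor on such an interval, $\max_{[0,t]}P^2w\le Ct^2\int_0^tP^2w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:asep}]
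Take $\zeta=q^{-N-D}$ in \eqref{eq:BO}, and note that $q^D\le\ee^{-\theta}$. On the event $h_t(x)\ge N+2D$, the product on the left is at least $1-q^D/(1-q)\ge1-(\nu+1)\ee^{-\theta}$. On the right, each point $z<N$ contributes a factor at most $\ee^{-\theta}$. With $\#=|Z\cap[0,N)|$, the determinantal structure gives
\[
\Pi\le\E\,\ee^{-\theta\#}=\prod_{i=1}^N\big(\chi_i+\ee^{-\theta}(1-\chi_i)\big),
\]
where $\chi_i\in(0,1)$ are the eigenvalues of the matrix $\big(\int_0^t\phi_i\phi_jw\big)_{0\le i,j<N}$. By Andr\'eief's identity, the probability $\prod_i\chi_i$ that $\#=0$ equals $\msf F(t)=\Q_0(h_t(x)\ge N)$. This proves (i).

Under the hypotheses of (ii), Lemma~\ref{lem:BW} gives $\chi_i\ge\ee^{-\Lambda}$ if $C_0$ is large enough. Let $\beta=(\min(\Lambda,\theta)-1)/\Lambda\in[0,1)$. The inequality $\chi+\ee^{-\theta}(1-\chi)\le\chi^\beta$ holds at $\chi=1$ and at $\chi=\ee^{-\Lambda}$. By concavity it holds in between. Multiplying over $i$ proves (ii).
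\end{proof}

\appendix

\section{A counting lemma}

\begin{lemma}\label{lem:count}
For $t,W\ge1$ and an integer $m\ge0$, the number of diagrams with $\|\lambda\|\le W$ and $h_\lambda\le\HH(t,\cdot)+m$ is at most $C\ee^t(W+1)^{2m}$.
\end{lemma}

\begin{proof}
Deleting the first $m$ rows and columns leaves a diagram with $h\le\HH(t,\cdot)$. The deleted part can be chosen in at most $(W+1)^{2m}$ ways. So it suffices to treat $m=0$.

Let $T=\lceil t\rceil$ and $\rho_y=\HH(t,y)-\HH(t,y+1)\in(0,1)$ for $-T\le y<T$. By convexity of $\HH$, the numbers $l_y=\log\frac{\rho_y}{1-\rho_y}$ are nonincreasing. If $h_\lambda\le\HH$, then $h_\lambda(y)=\HH(t,y)$ for $|y|\ge T$. So $\lambda$ is determined by its occupation variables $(\eta_y)_{-T\le y<T}$, and summation by parts gives
\[
\sum_y(\eta_y-\rho_y)l_y=\sum_{|y|<T}\big(h_\lambda(y)-\HH(t,y)\big)(l_y-l_{y-1})\ge0.
\]
Let $\mathrm S(\rho)=-\rho\log\rho-(1-\rho)\log(1-\rho)$. The last display shows that the product Bernoulli measure with densities $\rho_y$ gives each such $\lambda$ a mass of at least $\exp(-\sum_y\mathrm S(\rho_y))$. The sum is a Riemann sum of a function of bounded variation, so it is at most $2t\int_0^1\mathrm S(\rho)\,\dd\rho+C=t+C$.
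\end{proof}

\end{document}
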